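\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,amsfonts,bbm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\LL}{\textup{L}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Fs}{\mathcal{F}_\ast}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The sharp nonlinear Hausdorff--Young inequality]{The sharp nonlinear Hausdorff--Young inequality for even and for large exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kova\v{c}, Oliveira e Silva, and Rup\v{c}i\'{c} suggested that the nonlinear Hausdorff--Young inequality might hold with the Babenko--Beckner constant, and verified this for a class of small potentials.
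For general potentials the best known constant is $1$, due to Suragan.
We prove the sharp inequality for all potentials whenever the conjugate exponent is an even integer or is sufficiently large.
For the remaining exponents we obtain it up to a factor of $1.006$, and with no loss if the potential is small in $\LL^1$.
The main step combines a Hilbert space linearization with tensor powers and monotone transport.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the best constant in the Hausdorff--Young inequality for the $\textup{SU}(1,1)$ nonlinear Fourier transform. We begin with the linear model. Write $\widehat f(\xi)=\int_\R f(x)e^{-2\pi ix\xi}\dd x$, let $p\in(1,2]$, and let $q=\frac p{p-1}$. The sharp inequality
\begin{equation}\label{sharpHY}
\|\widehat f\|_q\le \B_p\|f\|_p,\qquad \B_p=p^{\frac1{2p}}q^{-\frac1{2q}},
\end{equation}
is due to Babenko \cite{B61} for even integers $q$ and to Beckner \cite{B75} in general. Let $\mathfrak G$ be the set of Gaussians $ce^{-\alpha x^2+vx}$, where $\alpha>0$ and $c,v\in\mathbb C$. For $p<2$ these are the only extremizers, by a theorem of Lieb \cite{L90}, and Christ \cite{C14} proved that there is $c_p>0$ such that every nonzero $f\in\LL^p(\R)$ satisfies
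\begin{equation}\label{Christ}
\|\widehat f\|_q\le(\B_p-c_p\eta^2)\|f\|_p,\qquad \eta=\inf_{G\in\mathfrak G}\frac{\|f-G\|_p}{\|f\|_p}.
\end{equation}

We turn to the nonlinear transform. Given a \emph{potential} $f\in\LL^1(\R)$ and $\xi\in\R$, put $F(x)=f(x)e^{-2\pi ix\xi}$ and solve
\begin{equation}\label{ODE}
\frac{\partial}{\partial x}\begin{bmatrix}a\\ b\end{bmatrix}
=\begin{bmatrix}0&\overline{F(x)}\\ F(x)&0\end{bmatrix}\begin{bmatrix}a\\ b\end{bmatrix},
\qquad \begin{bmatrix}a(-\infty)\\ b(-\infty)\end{bmatrix}=\begin{bmatrix}1\\0\end{bmatrix}.
\end{equation}
The values $a_f(\xi)$, $b_f(\xi)$ of the solution at $x=+\infty$ form the nonlinear Fourier transform of $f$. They satisfy $|a_f|^2-|b_f|^2=1$, and the substitute for $|\widehat f|$ is
\[ H_f(\xi)=\big(\log|a_f(\xi)|^2\big)^{\frac12}. \]
Under unimodular multiples, translations, modulations, and the dilations $f\mapsto\lambda^{-1}f(\lambda^{-1}\cdot)$, the function $H_f$ transforms exactly as $|\widehat f|$ does. Gr\"onwall's inequality gives $|a_f|+|b_f|\le e^{\|f\|_1}$, and hence
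\begin{equation}\label{RL}
H_f^2\le2\log\cosh\|f\|_1\le\|f\|_1^2 .
\end{equation}

Let $C_p$ be the least constant such that $\|H_f\|_q\le C_p\|f\|_p$ for all $f\in\LL^1(\R)\cap\LL^p(\R)$. Its finiteness for $p<2$ comes from the work of Christ and Kiselev \cite{CK01a}, \cite{CK01b}. Muscalu, Tao, and Thiele \cite{MTT03} asked whether $C_p$ stays bounded as $p\to2$. Kova\v{c} \cite{K12} settled the Cantor group model of this question, and Suragan \cite{S26} recently settled the question itself by proving that $C_p\le1$.

Small Gaussians show that $C_p\ge\B_p$. Kova\v{c}, Oliveira e Silva, and Rup\v{c}i\'{c} \cite{KOR19} raised the conjecture that $C_p=\B_p$ and supported it with the following result. Given $p\in(1,2)$, $A>0$, and $\lambda\in(0,1)$, there are $\delta,\varepsilon>0$ such that $\|H_f\|_q\le(\B_p-\varepsilon\|f\|_1^2)\|f\|_p$ whenever $\|f\|_1\le\delta$ and some set $S$ of finite positive measure satisfies
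\begin{equation}\label{KOR}
\|f\|_{\LL^1(S)}\ge\lambda\|f\|_1,\qquad \|f\|_p^p\le A|S|^{1-p}\|f\|_1 .
\end{equation}
To our knowledge, $C_p$ had not been determined for any $p\in(1,2)$. Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $q_0<\infty$ with the following property. Let $p\in(1,2)$, and suppose that $q=\frac p{p-1}$ is an even integer or that $q\ge q_0$. Then
\begin{equation}\label{mainineq}
\big\|(\log|a_f|^2)^{\frac12}\big\|_{\LL^q(\R)}\le\B_p\|f\|_{\LL^p(\R)}
\end{equation}
for every $f\in\LL^1(\R)\cap\LL^p(\R)$. Consequently, $C_p=\B_p$ for these exponents.
\end{theorem}

Two further results apply to all exponents.

\begin{theorem}\label{thm:all}
For every $p\in(1,2)$ we have $C_p<1$ and $C_p\le1.006\,\B_p$.
\end{theorem}

\begin{theorem}\label{thm:small}
For every $p\in(1,2)$ there are $\delta,\varepsilon>0$, depending only on $p$, such that every nonzero $f\in\LL^p(\R)$ with $\|f\|_1\le\delta$ satisfies
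\[ \|H_f\|_q\le\big(\B_p-\varepsilon\Delta_p(f)\big)\|f\|_p,\qquad
\Delta_p(f)=\inf_{G\in\mathfrak G}\Big(\|G\|_1^2+\frac{\|f-G\|_p^2}{\|f\|_p^2}\Big). \]
\end{theorem}

\noindent We record some comments on these statements.
\begin{itemize}
\item We do not prove the conjecture in full. For $q<q_0$ not an even integer, and potentials that are not small in $\LL^1$, there remains the gap left by Theorem \ref{thm:all}. We have not computed a value of $q_0$.

\item One has $0<\Delta_p(f)\le1$. The upper bound comes from $G=0$, and positivity holds because a sequence tending to $0$ in $\LL^1$ cannot tend to $f$ in $\LL^p$. Thus Theorem \ref{thm:small} gives \eqref{mainineq}, with strict inequality, without the conditions \eqref{KOR}.

\item Theorem \ref{thm:small} contains the theorem of \cite{KOR19}. Indeed, if \eqref{KOR} holds and $\|f\|_1\le1$, then for each $G\in\mathfrak G$,
\[ \lambda\|f\|_1\le\|G\|_1+|S|^{\frac1q}\|f-G\|_p\le\|G\|_1+A^{\frac1p}\frac{\|f-G\|_p}{\|f\|_p}, \]
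so that $\Delta_p(f)\ge\lambda^2(1+A^{2/p})^{-1}\|f\|_1^2$.
\end{itemize}

Here is the plan of the proofs. In \S\ref{sec:prelim} we write $H_f=|Uf|$, where $U$ is a linear Hilbert space valued operator whose kernel depends on $f$. The idea of such a linearization, with the nonlinear background frozen, is due to Suragan \cite{S26}. He carried it out in the discrete setting, where one-sidedness of the spectrum gives orthogonality and interpolation then gives the constant $1$. We use a continuous version.

The new observation, in \S\ref{sec:even}, is that one-sidedness survives in tensor powers of $U$ along every curve on which all coordinates increase. We foliate $\R^m$ by such curves, using the monotone map that carries a Gaussian to $|f|^p$. This use of transport is modelled on Barthe's proof \cite{Ba98} of the sharp Young inequality. It yields the even case of Theorem \ref{thm:main}, and also Theorem \ref{thm:all}.

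In \S\ref{sec:large} we show that counterexamples with $q\to\infty$ can be trimmed until they are small in $\LL^1$ and have nearly constant phase at the relevant frequencies. For such potentials $\|H_f\|_q<\|\widehat f\|_q$, a contradiction. Theorem \ref{thm:small} is proved in \S\ref{sec:small}. There we follow \cite{KOR19} in separating potentials far from and close to Gaussians, and in using the sign of the quartic term. A finer multilinear estimate replaces \eqref{KOR}. Three lemmata are proved at the end, in \S\ref{sec:proofs}.

We shall also need the function $\Fs f(\xi)=\sup_I|\widehat{f\mathbbm 1_I}(\xi)|$, where $I$ runs over all intervals, and the Menshov--Paley--Zygmund inequality (see \cite{MS13})
\begin{equation}\label{MPZ}
\|\Fs f\|_q\le M_p\|f\|_p,\qquad 1<p<2 .
\end{equation}
Interpolation with $\Fs f\le\|f\|_1$ shows that $M_p$ is bounded in the range $q\ge4$.

\smallskip
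\noindent{\bf Notation.}
The norm of $\LL^r(\R)$ is $\|\cdot\|_r$, also for Hilbert space valued functions. Hilbert norms are written $|\cdot|$, inner products are linear in the first variable, and $\sgn z=z/|z|$, with any unit value at $z=0$. Constants implied by $\lesssim$ and $O$ are absolute, except in \S\ref{sec:small}, where they may depend on $p$.

\section{First reduction}\label{sec:prelim}

Call a continuous map $K$ from $\R^2$ to the unit sphere of a complex Hilbert space a \emph{causal kernel} if, for $y<x$,
\[ \langle K(y,\xi),K(x,\xi)\rangle=e^{2\pi i(x-y)\xi}\,\Theta(x,y,\xi), \]
where $\Theta(x,y,z)$ is continuous on $\{y<x,\ \im z\ge0\}$, holomorphic in $z$ for $\im z>0$, and bounded by $1$. The associated operator is
\[ Ug(\xi)=\int_\R g(x)K(x,\xi)\dd x,\qquad g\in\LL^1(\R). \]
Clearly $\|Ug\|_\infty\le\|g\|_1$. We also have $|Ug(\xi)|^2=2\re R_g(\xi)$, where
\begin{equation}\label{defR}
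R_g(z)=\iint_{y<x}g(y)\overline{g(x)}\,e^{2\pi i(x-y)z}\,\Theta(x,y,z)\dd x\dd y .
\end{equation}
This function is bounded and holomorphic in the upper half-plane, and continuous up to the boundary. For $t>0$, the Poisson formula and Young's inequality give
\[ \int_\R\frac{t^2|Ug(\xi)|^2}{\xi^2+t^2}\dd\xi=2\pi t\re R_g(it)
\le2\pi t\iint_{y<x}|g(x)g(y)|e^{-2\pi t(x-y)}\dd x\dd y\le\|g\|_2^2 . \]
Letting $t\to\infty$, and then interpolating, we obtain
\begin{equation}\label{one}
\|Ug\|_2\le\|g\|_2,\qquad \|Ug\|_q\le\|g\|_p\quad(1<p<2).
\end{equation}

We now attach a causal kernel to a potential $f\in\LL^1(\R)$. Suppressing $\xi$, let
\[ M(x,y)=\begin{bmatrix}a(x,y)&\overline{b(x,y)}\\ b(x,y)&\overline{a(x,y)}\end{bmatrix} \]
be the transfer matrix of \eqref{ODE} from $y$ to $x$, and omit the argument $y$ when $y=-\infty$. Define
\[ K(x,\xi)=e^{-2\pi ix\xi}\Big(\sqrt{n+1}\;b(x)^n\,\overline{a(x)}^{\,-n-2}\Big)_{n\ge0}\in\ell^2 . \]
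Since $\sum_n(n+1)w^n=(1-w)^{-2}$ and $M(x,y)=M(x)M(y)^{-1}$,
\[ \langle K(y,\xi),K(x,\xi)\rangle=\frac{e^{2\pi i(x-y)\xi}}{\big(a(x)\overline{a(y)}-\overline{b(x)}b(y)\big)^2}=\frac{e^{2\pi i(x-y)\xi}}{a(x,y)^2}. \]
In particular $|K|=1$. For finite $y<x$, the functions $a=a(x,y)$ and $\beta=e^{2\pi ixz}b(x,y)$ extend to entire functions of $z=\xi$ which solve $\partial_xa=\overline f\beta$ and $\partial_x\beta=fa+2\pi iz\beta$. Hence
\[ \partial_x(|a|^2-|\beta|^2)=4\pi(\im z)|\beta|^2, \]
so $|a(x,y)|\ge1$ for $\im z\ge0$. Therefore $K$ is causal, with $\Theta=a(x,y)^{-2}$.

For real $\xi$, the matrix $\partial_yM(x,y)$ has first column $-F(y)\big[\overline{b(x,y)}\ \ \overline{a(x,y)}\big]^T$. This gives
\[ \partial_y\frac{b(x,y)}{a(x,y)}=-\frac{F(y)}{a(x,y)^2},\qquad\text{whence}\qquad \frac{b(x)}{a(x)}=\int_{-\infty}^x\frac{F(y)}{a(x,y)^2}\dd y . \]
As $\partial_x\log a(x)=\overline{F(x)}\,b(x)/a(x)$, one more integration shows that
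\begin{equation}\label{lin}
a_f=e^{R_f},\qquad H_f=|Uf| .
\end{equation}
Together, \eqref{one} and \eqref{lin} give Suragan's inequality $\|H_f\|_q\le\|f\|_p$.

\section{Even exponents}\label{sec:even}

By \eqref{lin}, the even case of Theorem \ref{thm:main} follows from the next statement.

\begin{proposition}\label{prop:even}
Let $K$ be a causal kernel and let $q=2m$, with $m$ a positive integer. Then $\|Ug\|_q\le\B_p\|g\|_p$ for all $g\in\LL^1(\R)\cap\LL^p(\R)$.
\end{proposition}

\begin{proof}
By approximation in $\LL^1\cap\LL^p$ and Fatou's lemma, we may assume that $|g|$ is continuous and strictly positive, and that $\|g\|_p=1$. Let $T$ be the increasing $C^1$ diffeomorphism of $\R$ with
\[ |g(T(t))|^p\,T'(t)=e^{-\pi t^2}. \]
Then $Ug(\xi)=\int_\R e^{-\pi t^2/p}\,w(t)K(T(t),\xi)\dd t$, where $|w|=(T')^{1/q}$.

Take the $m$-th tensor power of this identity. Write points of $\R^m$ as $\sigma+\tau(1,\dots,1)$, with $\tau\in\R$ and $\sigma$ in the hyperplane $\Pi=\{\sum_j\sigma_j=0\}$. Lebesgue measure becomes $\sqrt m\dd\tau\dd\sigma$, and the squared length is $|\sigma|^2+m\tau^2$. Thus
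\begin{equation}\label{tensor}
(Ug)^{\otimes m}=\sqrt m\int_\Pi e^{-\pi|\sigma|^2/p}\,W_\sigma\dd\sigma,
\end{equation}
where
\[ W_\sigma(\xi)=\int_\R e^{-\pi m\tau^2/p}\prod_{j=1}^mw(\sigma_j+\tau)\ \bigotimes_{j=1}^mK\big(T(\sigma_j+\tau),\xi\big)\dd\tau . \]
By Fubini's theorem, the last integral converges absolutely for almost every $\sigma$.

Fix such a $\sigma$ and use $X=\sum_jT(\sigma_j+\tau)$ as the variable of integration. The map $\tau\mapsto X$ is an increasing diffeomorphism of $\R$. As a function of $(X,\xi)$, the tensor product in $W_\sigma$ is again a causal kernel. Indeed, all the points $T(\sigma_j+\tau)$ increase with $X$, and inner products of elementary tensors factor. The exponentials therefore combine to $e^{2\pi i(X-Y)\xi}$, and the remaining factor is a product of $m$ functions $\Theta$. Applying the $\LL^2$ bound in \eqref{one} to this kernel, and recalling that $\frac2q=\frac1m$, we get
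\[ \|W_\sigma\|_2^2\le\int_\R e^{-2\pi m\tau^2/p}\,\frac{\prod_jT'(\sigma_j+\tau)^{1/m}}{\sum_jT'(\sigma_j+\tau)}\dd\tau\le\frac1m\Big(\frac pq\Big)^{\frac12}. \]
The second step is the inequality between the geometric and arithmetic means. Minkowski's inequality in \eqref{tensor} now yields
\[ \|Ug\|_q^m=\big\|(Ug)^{\otimes m}\big\|_2\le p^{\frac{m-1}2}\Big(\frac pq\Big)^{\frac14}=p^{\frac{2m-1}4}q^{-\frac14}=\B_p^m.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
With $s=\frac1q$ we have $\log\B_p=\phi(s)$, where
\[ \phi(s)=\tfrac12\big(s\log s-(1-s)\log(1-s)\big),\qquad \phi''(s)=\frac{1-2s}{2s(1-s)} . \]
Let $\psi$ be the piecewise affine function that agrees with $\phi$ at the points $\frac1{2m}$, $m\ge1$. For fixed $f$ the operator $U$ is linear, so Proposition \ref{prop:even} and the Riesz--Thorin theorem give $\log C_p\le\psi(s)$. This is negative for $0<s<\frac12$.

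It remains to bound $\psi-\phi$. On $[\frac1{2m+2},\frac1{2m}]$ with $m\ge2$ we have $\phi''\le m+1$, so $\psi-\phi\le\frac1{32m^2(m+1)}\le\frac1{384}$. On $[\frac14,\frac12]$ put $y=\frac12-s$. There $\phi''\le\frac{16}3y$, so
\[ \psi-\phi\le\tfrac89\,y\big(\tfrac1{16}-y^2\big)\le\frac1{108\sqrt3}. \]
Both bounds are less than $\log1.006$.
\end{proof}

\section{Large exponents}\label{sec:large}

We first state three lemmata. To a nonzero potential we associate the probability densities
\[ \mu=\frac{|f|^p}{\|f\|_p^p},\qquad \nu=\frac{H_f^q}{\|H_f\|_q^q}, \]
and we use the same letters for the corresponding measures. The first lemma says that a nearly extremal $f$ lives at a single scale.

\begin{lemma}\label{lm:scale}
If $q>2$ and $f\neq0$ is bounded and compactly supported, then
\[ \iint\exp\Big(-\frac{|\log\mu(x)+\log\nu(\xi)|}q\Big)\mu(x)\nu(\xi)\dd x\dd\xi\ \ge\ \frac{\|H_f\|_q}{\|f\|_p}-\frac2q . \]
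\end{lemma}

The second lemma allows us to discard a part of the potential that may be large in $\LL^1$.

\begin{lemma}\label{lm:perturb}
If $f_0$ and $h$ are bounded and compactly supported, and $\|f_0\|_1\le6$, then
\[ \big\|\min\{1,|H_{f_0+h}-H_{f_0}|\}\big\|_4\lesssim\|h\|_{4/3}. \]
\end{lemma}

The third concerns the difference $P_f=H_f^2-|\widehat f|^2$ and the quartic expression
\[ \Q f(\xi)=4\re\int_{x_1<x_2<x_3<x_4}F(x_1)F(x_2)\overline{F(x_3)F(x_4)}\dd x . \]
Part (a) is essentially contained in \cite{KOR19}.

\begin{lemma}\label{lm:expand}
Let $\|f\|_1,\|G\|_1\le\delta\le\frac1{16}$ and $h=f-G$. The following hold pointwise.
\begin{itemize}
\item[(a)] $|P_f|+|\Q f|\lesssim\|f\|_1^2(\Fs f)^2$ and $|P_f+\Q f|\lesssim\|f\|_1^4(\Fs f)^2$.
\item[(b)] $|P_f-P_G|\lesssim\delta^2(\Fs h)^2+\delta\|G\|_1(\Fs G)(\Fs h)$.
\end{itemize}
\end{lemma}

We now complete the proof of Theorem \ref{thm:main}. Suppose that \eqref{mainineq} fails along a sequence of exponents $q\to\infty$, and choose a counterexample $f$ for each of them. The index of the sequence is suppressed, limits and $o(1)$ refer to it, and $q$ is assumed large. Since $a_f(\xi)$ depends continuously on $f\in\LL^1$, Fatou's lemma lets us take $f$ bounded and compactly supported. Put $\ell=\|f\|_p$. Then
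\begin{equation}\label{viol}
\B_p\,\ell<\|H_f\|_q\le\ell,\qquad \B_p^q\ge q^{-\frac12},\qquad \B_p\to1 .
\end{equation}

\smallskip\noindent\emph{Step 1: Normalization.}
Regard $X=\frac1q\log\mu(x)$ and $Y=\frac1q\log\nu(\xi)$ as independent random variables under $\mu\otimes\nu$. Lemma \ref{lm:scale} and \eqref{viol} show that $X+Y\to0$ in probability. A dilation of $f$ adds an arbitrary constant to $X$, so we may assume that $0$ is a median of $X$. By independence, $\mathbb P(|Y|>\epsilon)\le2\,\mathbb P(|X+Y|>\epsilon)$ for each $\epsilon>0$. Hence $Y\to0$, and then $X\to0$, in probability. Since $e^Y=H_f/\|H_f\|_q$, we have
\begin{equation}\label{conc}
X\to0\ \text{ in $\mu$-probability},\qquad H_f/\ell\to1\ \text{ in $\nu$-probability}.
\end{equation}

\smallskip\noindent\emph{Step 2: $\ell\le3$.}
Cut $f$ at a point into pieces $f_1,f_2$ with $\|f_i\|_p^p=\ell^p/2$. Multiplying transfer matrices gives $|a_f|\le2|a_{f_1}||a_{f_2}|$, that is, $H_f^2\le\log4+H_{f_1}^2+H_{f_2}^2$. If $\ell>3$, then by \eqref{conc} we have $H_f^2\ge8$ on a set of $\nu$-measure at least $\frac12$. On that set $H_{f_1}^2+H_{f_2}^2\ge\frac45H_f^2$. Thus
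\[ \tfrac45\,2^{-\frac2q}\B_p^2\ell^2\le\|H_{f_1}^2+H_{f_2}^2\|_{q/2}\le2^{1-\frac2p}\ell^2, \]
which is false for large $q$.

\smallskip\noindent\emph{Step 3: We may assume that $\|f\|_1=(1+o(1))\ell$.}
For integers $j\ge k_0=\lceil q\rceil$, let
\[ h_j=f\mathbbm 1_{\{\mu\le e^{-j}\}},\qquad t_j=\|h_j\|_p^p/\ell^p . \]
Note that $|f|=\ell\mu e^{-X}$, and that $e^{-X}\le e^2$ where $\mu>e^{-k_0}$. By \eqref{conc} and bounded convergence, $t_{k_0}=o(1)$ and $\|f-h_{k_0}\|_1=(1+o(1))\ell$.

Let $k\ge k_0$ be the first index with $t_k\ge e^{-k/2}$, and put $h=h_k$ and $t=t_k$. If there is no such index, put $h=0$ and $t=0$. In both cases $t=o(1)$. The function $f_0=f-h$ satisfies
\[ 0\le\|f_0\|_1-\|f-h_{k_0}\|_1\le\ell\sum_{j\ge k_0}e^{\frac{j+1}q}e^{-\frac j2}=o(\ell), \]
so $\|f_0\|_1=(1+o(1))\ell$.

We claim that $f_0$ is still a counterexample. We may suppose that $h\ne0$. From $\mu\le e^{-k}$ on the set where $h\neq0$, and $t^{-1/4}\le e^{k/8}$, we obtain
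\begin{equation}\label{hsmall}
\|h\|_{4/3}\le\ell\,t^{\frac34}e^{-k(\frac14-\frac1q)}\le\ell\,t\,e^{-\frac q{10}} .
\end{equation}
Let $U$ be the operator attached to $f$, so that $H_f\le\|f_0\|_1+|Uh|$, and let $\mathcal A=\{|Uh|>\ell/100\}$. On $\mathcal A$ we have $H_f\le201|Uh|$. By \eqref{one} and $t=o(1)$,
\[ \int_{\mathcal A}H_f^q\le201^q\|h\|_p^q=201^qt^{q-1}\ell^q\le e^{-q}t\,\ell^q . \]
Off $\mathcal A$ we have $H_f\le1.02\,\ell\le4$, and therefore
\[ H_f^q-H_{f_0}^q\le4qH_f^{q-1}\min\{1,|H_f-H_{f_0}|\}. \]
Moreover, $\frac43(q-1)=q+\frac{q-4}3$ gives $\|H_f^{q-1}\mathbbm 1_{\mathcal A^c}\|_{4/3}\le1.02^{q/4}\ell^{q-1}$. H\"older's inequality, Lemma \ref{lm:perturb}, and \eqref{hsmall} now yield
\[ \|H_f\|_q^q-\|H_{f_0}\|_q^q\le O\big(qe^{-\frac q{11}}\big)\,t\,\ell^q\le\B_p^q\,t\,\ell^q . \]
Hence $\|H_{f_0}\|_q^q>\B_p^q(1-t)\ell^q\ge\B_p^q\|f_0\|_p^q$, as claimed.

Passing from $f$ to $f_0$ changes $\ell$ by a factor $1+o(1)$ and preserves the first property in \eqref{conc}. By Lemma \ref{lm:scale}, it then preserves the second as well. We rename $f_0$ as $f$.

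\smallskip\noindent\emph{Step 4: The contradiction.}
Let $L=\|f\|_1$. By \eqref{conc} and Step 3, there are sets $\Omega$ with $\nu(\Omega)\to1$ on which $H_f\ge(1-o(1))L$ uniformly. In view of \eqref{RL}, this forces $L\to0$. Lemma \ref{lm:expand}(a) then gives $P_f=O(L^4)$, so $|\widehat f|\ge(1-o(1))L$ on $\Omega$. For $\xi\in\Omega$ and $\omega=\sgn\widehat f(\xi)$, the Cauchy--Schwarz inequality shows that
\[ \big\|F-\omega|F|\big\|_1^2\le L\int_\R|F|\,|\sgn F-\omega|^2=2L\big(L-|\widehat f(\xi)|\big)=o(L^2). \]
Replacing $F$ by $\omega|F|$ in the definition of $\Q f(\xi)$ produces the value $L^4/6$, with an error $o(L^4)$. Consequently,
\[ -P_f\ge\tfrac17L^4\ge\tfrac17L^2H_f^2\quad\text{on }\Omega . \]
By convexity, $|\widehat f|^q\ge H_f^q-\frac q2H_f^{q-2}P_f$ everywhere. We integrate this, using Lemma \ref{lm:expand}(a) and H\"older's inequality off $\Omega$, and get
\[ \|\widehat f\|_q^q-\|H_f\|_q^q\ge\frac q2L^2\|H_f\|_q^q\Big(\frac{\nu(\Omega)}7-O(1)\,\nu(\Omega^c)^{1-\frac2q}\,\frac{\|\Fs f\|_q^2}{\|H_f\|_q^2}\Big). \]
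The last quotient is bounded, by \eqref{MPZ} and \eqref{viol}, so the right-hand side is positive for large $q$. Thus $\|H_f\|_q<\|\widehat f\|_q\le\B_p\|f\|_p$ by \eqref{sharpHY}. This contradiction proves Theorem \ref{thm:main}, subject to the lemmata.

\section{Small potentials}\label{sec:small}

Here we prove Theorem \ref{thm:small}. Let $m=\frac q2>1$, which need not be an integer, and let $\eta$ be as in \eqref{Christ}. The letter $c$ denotes positive constants depending only on $p$. It suffices to show that
\begin{equation}\label{goal}
\|H_f^2\|_m\le\big(\B_p^2-c\,\Delta_p(f)\big)\|f\|_p^2 .
\end{equation}
From \eqref{Christ} we have $\|\widehat f\|_q^2\le(\B_p^2-c\eta^2)\|f\|_p^2$. We shall choose a small $\eta_0>0$ first, and $\delta$ afterwards.

\smallskip\noindent\emph{Case 1: $\eta\ge\eta_0$.}
By Lemma \ref{lm:expand}(a) and \eqref{MPZ},
\[ \|H_f^2\|_m\le\|\widehat f\|_q^2+\|P_f\|_m\le\big(\B_p^2-c\eta_0^2+O(\delta^2)\big)\|f\|_p^2 . \]
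Since $\Delta_p(f)\le1$, this gives \eqref{goal} for small $\delta$.

\smallskip\noindent\emph{Case 2: $\eta<\eta_0$.}
Choose $G\in\mathfrak G$ so that $h=f-G$ satisfies $\|h\|_p\le2\eta\|f\|_p$. If $\eta=0$, then $f$ is an extremizer of \eqref{sharpHY}, and we take $G=f$. By the symmetries we may assume that $G=\ell\gamma$, where $\gamma(x)=e^{-\pi x^2}$ and now $\ell=\|G\|_1$. For small $\eta_0$, the norm $\|f\|_p$ is comparable to $\ell$, we have $\|h\|_p\lesssim\eta\ell$, and
\[ \delta\ge\|f\|_1\ge\|G\|_{\LL^1([0,1])}-\|h\|_p\ge c\ell . \]
Lemma \ref{lm:expand}, applied with $O(\delta)$ in place of $\delta$, and \eqref{MPZ} give
\[ \|P_f+\ell^4\Q\gamma\|_m\le\|P_f-P_G\|_m+\|P_G+\Q G\|_m\lesssim\delta^2\eta^2\ell^2+\delta\eta\ell^3+\ell^6\lesssim\delta(\eta^2+\ell^2)\ell^2 . \]
Put $\varphi=|\widehat f|^2/\ell^2$. Then $\|\varphi-\gamma^2\|_m\lesssim\eta$ and
\begin{equation}\label{almost}
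\ell^{-2}\|H_f^2\|_m\le\|\varphi-\ell^2\Q\gamma\|_m+O\big(\delta(\eta^2+\ell^2)\big).
\end{equation}
The norm of real $\LL^m$ is continuously differentiable away from $0$. Its derivative at $\gamma^2$ in the direction $\Q\gamma$ is a positive multiple of
\[ \int_\R\gamma^{q-2}\,\Q\gamma=4\int_{x_1<x_2<x_3<x_4}\widehat{\gamma^{q-2}}(x_1+x_2-x_3-x_4)\prod_{j=1}^4\gamma(x_j)\dd x, \]
which is positive, as observed in \cite[Lemma 4.1]{KOR19}. Therefore $\|\varphi-\ell^2\Q\gamma\|_m\le\|\varphi\|_m-c\ell^2$ when $\eta_0$ and $\delta$ are small. Inserting this and \eqref{Christ} into \eqref{almost}, and decreasing $\delta$, we find that
\[ \|H_f^2\|_m\le\big(\B_p^2-c(\eta^2+\ell^2)\big)\|f\|_p^2 . \]
Since $\Delta_p(f)\le\ell^2+4\eta^2$, we again have \eqref{goal}.

\section{Proofs of lemmata}\label{sec:proofs}

\begin{proof}[Proof of Lemma \ref{lm:scale}]
Let $U$ be the operator attached to $f$. On the strip $0\le\re s\le\frac12$, consider
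\[ \Phi(s)=\int_\R\big\langle U(\mu^{1-s}\sgn f)(\xi),\,\sgn(Uf(\xi))\big\rangle\,\nu(\xi)^{1-s}\dd\xi . \]
Both densities belong to $\LL^1\cap\LL^\infty$. By \eqref{one}, $\Phi$ is therefore bounded and continuous on the strip and holomorphic inside, and $|\Phi|\le1$ on the line $\re s=\frac12$. By \eqref{lin}, $\Phi(\frac1q)=\|H_f\|_q/\|f\|_p$. On the imaginary axis,
\[ \Phi(it)=\iint e^{-itV}Z(x,\xi)\,\mu(x)\nu(\xi)\dd x\dd\xi,\qquad V=\log\mu(x)+\log\nu(\xi), \]
where $|Z|\le1$ and $Z$ does not depend on $t$.

We represent $\Phi(\frac1q)$ by the harmonic measure of the strip. The line $\re s=\frac12$ has mass $\frac2q$. The bounded harmonic function equal to $e^{-itV}$ on the imaginary axis and to $0$ on the other line takes at $\frac1q$ the value
\[ \frac{\sinh\big((\frac12-\frac1q)V\big)}{\sinh(V/2)}\in\big[0,e^{-|V|/q}\big]. \]
The lemma follows by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:perturb}]
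For an interval $I$, let $M_I$ be the full transfer matrix of the potential $h_I=h\mathbbm 1_I$. Let $R^I$ be the function \eqref{defR} for this potential, taken with $g=h_I$, so that the upper left entry of $M_I$ is $e^{R^I}$. From $|b|^2=|a|^2-1$ we get
\[ d_I:=\min\{1,\|M_I-\mathrm{Id}\|\}\lesssim|R^I|^{\frac12}. \]
The function $R^I$ is bounded and holomorphic in the upper half-plane, tends to $0$ along the imaginary axis, and has real part $\frac12H_{h_I}^2\in\LL^2$ on $\R$. Its imaginary part on $\R$ is thus the Hilbert transform of its real part. Hence $\|R^I\|_2\le\|H_{h_I}\|_4^2$, and $\|d_I\|_4\lesssim\|h_I\|_{4/3}$.

Next we use the dyadic decomposition of Christ and Kiselev \cite{CK01a}. Take nested partitions $\mathcal P_k$ of $\R$ into $2^k$ intervals carrying equal parts of $\int|h|^{4/3}$, and set $\Sigma=\sum_{k\ge0}\max_{I\in\mathcal P_k}d_I$. Then
\[ \|\Sigma\|_4\lesssim\sum_{k\ge0}2^{\frac k4}2^{-\frac{3k}4}\|h\|_{4/3}\lesssim\|h\|_{4/3}. \]
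It is therefore enough to show that $|H_{f_0+h}-H_{f_0}|\lesssim\Sigma$ at each $\xi$ where $\Sigma<1$.

Fix such a $\xi$. Up to a set on which $h$ vanishes almost everywhere, each half-line $(-\infty,x]$ is a disjoint union of intervals, at most one from each $\mathcal P_k$. The transfer matrix $M_h(x)$ of $h$ is the ordered product of the corresponding $M_I$. Hence
\[ \|M_h(x)^{\pm1}-\mathrm{Id}\|\le e^\Sigma-1\le2\Sigma\qquad\text{for all }x . \]
Write $M_{f_0+h}(x)=M_h(x)N(x)$, and let $W$ be the coefficient matrix in \eqref{ODE} for $f_0$. Then
\[ N'=M_h^{-1}WM_hN,\qquad \|M_h^{-1}WM_h-W\|\lesssim\Sigma\,|f_0| . \]
Since $\|f_0\|_1\le6$, Gr\"onwall's inequality gives $\|N(x)-M_{f_0}(x)\|\lesssim\Sigma$, and so $|b_{f_0+h}-b_{f_0}|\lesssim\Sigma$. Finally, $H=(\log(1+|b|^2))^{1/2}$ is a Lipschitz function of $b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:expand}]
Iterating \eqref{ODE} gives $a_f=1+T_2+T_4+\cdots$, where
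\[ T_n=\int_{x_1<\dots<x_n}F(x_1)\overline{F(x_2)}\cdots F(x_{n-1})\overline{F(x_n)}\dd x . \]
We expand $H_f^2=2\re\log a_f$ as an absolutely convergent series. The part of degree $2$ is $2\re T_2=|\widehat f|^2$. The part of degree $4$ is $2\re(T_4-\frac12T_2^2)$, which equals $-\Q f$, as one sees by ordering the four variables in $T_2^2$. In general, the part of degree $n$ is the real part of a sum of at most $2^n$ products $T_{n_1}\cdots T_{n_r}$, with $n_1+\dots+n_r=n$ and with coefficients of modulus at most $2$.

Number the variables of such a product consecutively from $1$ to $n$, and put a function $\phi_k$ in place of $f$ at the $k$-th position. Suppose that $|i-j|\ge2$. Once the other variables are fixed, $x_i$ and $x_j$ range independently over intervals. The product is therefore bounded in modulus by
\begin{equation}\label{twoslots}
(\Fs\phi_i)(\Fs\phi_j)\prod_{k\ne i,j}\|\phi_k\|_1 .
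\end{equation}
Taking all $\phi_k=f$ and summing over $n\ge4$, or over $n\ge6$, proves (a).

For (b), substitute $f=G+h$, where $\|h\|_1\le2\delta$. Each product of degree $n\ge4$ contributes to $P_f-P_G$ fewer than $2^n$ terms, all of which contain $h$. If $h$ occupies two non-consecutive positions, then \eqref{twoslots} bounds the term by $(\Fs h)^2(2\delta)^{n-2}$. Otherwise $h$ occupies one position or two consecutive ones. Since $n\ge4$, some $h$ is then at distance at least $2$ from some $G$, and there is at least one more $G$. In this case \eqref{twoslots} gives $(\Fs h)(\Fs G)\|G\|_1(2\delta)^{n-3}$. Multiplying these bounds by $2\cdot4^n$ and summing over $n\ge4$ proves (b).
\end{proof}

\begin{thebibliography}{KOR19}

\bibitem[Bab61]{B61} K. I. Babenko, \emph{An inequality in the theory of Fourier integrals}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{25} (1961), 531--542.

\bibitem[Bar98]{Ba98} F. Barthe, \emph{Optimal Young's inequality and its converse: a simple proof}, Geom. Funct. Anal. \textbf{8} (1998), 234--242.

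\bibitem[Bec75]{B75} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. (2) \textbf{102} (1975), 159--182.

\bibitem[Chr14]{C14} M. Christ, \emph{A sharpened Hausdorff--Young inequality}, preprint (2014), arXiv:1406.1210.

\bibitem[CK01a]{CK01a} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem[CK01b]{CK01b} M. Christ and A. Kiselev, \emph{WKB asymptotic behavior of almost all generalized eigenfunctions for one-dimensional Schr\"odinger operators with slowly decaying potentials}, J. Funct. Anal. \textbf{179} (2001), 426--447.

\bibitem[Kov12]{K12} V. Kova\v{c}, \emph{Uniform constants in Hausdorff--Young inequalities for the Cantor group model of the scattering transform}, Proc. Amer. Math. Soc. \textbf{140} (2012), 915--926.

\bibitem[KOR19]{KOR19} V. Kova\v{c}, D. Oliveira e Silva, and J. Rup\v{c}i\'{c}, \emph{A sharp nonlinear Hausdorff--Young inequality for small potentials}, Proc. Amer. Math. Soc. \textbf{147} (2019), 239--253.

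\bibitem[Lie90]{L90} E. H. Lieb, \emph{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990), 179--208.

\bibitem[MS13]{MS13} C. Muscalu and W. Schlag, \emph{Classical and multilinear harmonic analysis, Vol.~II}, Cambridge University Press, 2013.

\bibitem[MTT03]{MTT03} C. Muscalu, T. Tao, and C. Thiele, \emph{A Carleson theorem for a Cantor group model of the scattering transform}, Nonlinearity \textbf{16} (2003), 219--246.

\bibitem[Sur26]{S26} D. Suragan, \emph{The nonlinear Hausdorff--Young inequality}, preprint (2026), arXiv:2608.15895.

\end{thebibliography}

\end{document}
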